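\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\P{\mathbb P}\def\F{\mathbb F}\def\D{\mathbb D}
\def\V{\mathbb V}\def\E{\mathbb E}\def\co{\mathcal O}
\def\MW{\operatorname{MW}}\def\rk{\operatorname{rk}}
\def\tr{\operatorname{tr}}\def\IC{\mathrm{IC}}

\title{Elliptic Calabi-Yau threefolds: the highest Mordell-Weil rank is 15 or 16}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Mordell-Weil rank of an elliptic Calabi-Yau threefold is at most $16$. The previous bound was $28$. Over $\P^2$ we use the Bogomolov-Gieseker inequality for filtered local systems. Over Hirzebruch surfaces we compare areas of Shimura curves with determinants of lattices without roots. We also construct two rigid threefolds. One has rank $15$, so the bound is within one of optimal. The other has rank $13$ and no reducible fibers in codimension one, so that its F-theory gauge group is $U(1)^{13}$.
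\end{abstract}

\maketitle

\section{Introduction}

The rank of the Mordell-Weil group of an elliptic Calabi-Yau threefold $X\to B$ counts the abelian gauge factors of F-theory on $X$. How large it can be is thus a question both in geometry and in six-dimensional quantum gravity. Park and Taylor \cite{PT} deduced from anomaly cancellation that a purely abelian theory without tensor multiplets has at most $17$ such factors. Lee and Weigand \cite{LW} derived general bounds from probe strings. Grassi, Miranda, Paranjape, Srinivas and Weigand \cite{GMPSW} proved that $\rk\MW(X/B)\le 28$, and that the rank is at most $18$ over smooth rational bases other than $\P^2$.

The known examples lie well below these bounds. Grassi and Weigand \cite{GW} showed that the Namikawa-Rossi threefolds have rank $10$. Their fibrations are flat and have no reducible fibers in codimension one, so the gauge group is $U(1)^{10}$. Burek \cite{Bu} reached rank $12$, with reducible fibers over two curves.

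We show that the rank is always at most $16$ ({\it Theorem \ref{main}}). In Section \ref{secC} we construct a threefold of rank $15$, and one of rank $13$ which keeps the two properties of the fibrations in \cite{GW} just mentioned ({\it Theorem \ref{examples}}). The highest rank is therefore $15$ or $16$. We do not decide whether $16$ occurs.

Section \ref{secP} treats Weierstrass models over $\P^2$, with no assumption on the singularities of the discriminant ({\it Theorem \ref{plane}}). The sections define an extension of local systems, to which we apply an inequality of Mochizuki \cite{Mo}. Parabolic inequalities of this kind were applied to line arrangements by Panov \cite{Pa}. For earlier bounds over $\P^2$ with constant $j$-invariant see \cite{CL,Kl}.

Section \ref{secF} treats Hirzebruch surfaces ({\it Theorem \ref{ruled}}). Seventeen independent sections give a pencil of K3 surfaces with periods in a ternary lattice. The Calabi-Yau condition bounds its determinant from above ({\it Proposition \ref{area}}), and the sections bound it from below ({\it Proposition \ref{det}}). The first step extends the idea used in \cite{DHNT} for the lattices $U\oplus\langle 2n\rangle$. The second rests on the Kneser-Nishiyama method \cite{Ni}. Shimura curves and lattices without roots were used by Elkies \cite{El} to find elliptic surfaces of high rank over $\Q$.

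Calabi-Yau threefolds are smooth, complex and projective, with $K_X\simeq\co_X$ and $h^1(\co_X)=0$. Elliptic fibrations have a rational section. We write $U$ for the even unimodular lattice of signature $(1,1)$. Roots have square $2$ in positive definite lattices and $-2$ otherwise.

\section{The construction over a Shimura curve}\label{secC}

\begin{definition}
A \emph{pair} $(T,W)$ consists of even lattices of signatures $(2,1)$ and $(17,0)$, with an isomorphism of their discriminant forms. We set $d=\det W=|\det T|$. Gluing $T$ to $U\oplus W(-1)$ gives the K3 lattice $\Lambda$.

We identify one component $\D$ of the period domain of $T$ with the hyperbolic plane of negative lines in $T\otimes\R$. The group $\Gamma_T$ consists of the isometries of $T$ which preserve $\D$ and act trivially on $T^*/T$. We call $T$ \emph{primitive} if the integers $x^2/2$, $x\in T$, have no common factor.
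\end{definition}

Let $T_1=\langle-2\rangle\oplus A_2(8)$, with basis $a,w_1,w_2$, where $a^2=-2$, $w_i^2=16$ and $w_1\cdot w_2=8$. Put $T_2=T_1(2)$ and $\Gamma=\Gamma_{T_1}$. As $-1\notin\Gamma$, this group acts faithfully on $\D$. The reflection $s_u$ in a root $u$ lies in $\Gamma$ and acts as the half-turn about $u$.

\begin{lemma}\label{curve}
$\Gamma$ is generated by the $s_u$. The quotient $\Gamma\backslash\D$ is a $\P^1$ of area $4\pi$. Its orbifold points are the images of the roots; there are eight, all of order $2$.
\end{lemma}

\begin{proof}
The vectors $b_i=3a+w_i$ are roots, with $a\cdot b_i=-6$ and $b_1\cdot b_2=-10$. The triangle with vertices $a,b_1,b_1+b_2$ has angles $\pi/6,\pi/6,\pi/2$. The reflections in its sides preserve $T_1$: two are symmetries of $A_2$, and the third fixes $b_1,b_2$ and sends $a$ to $b_1+b_2-a$.

In the triangle group $(2,6,6)$, the normal closure of the half-turns about $a$ and $b_1$ is generated by reflections in roots. The quotient group is the tetrahedral group $(2,3,3)$. So this subgroup uniformizes a sphere with $4+4$ points of order $2$, of area $4\pi$. It equals $\Gamma$ by Proposition \ref{area}(1).
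\end{proof}

In the next two lemmas we use that a binary lattice with $x^2/2$, $y^2/2$ and $x\cdot y$ all odd is isometric to $A_2$ over $\Z_2$.

\begin{lemma}\label{W1}
There is a pair $(T_1,W_1)$ such that $W_1$ has root system $A_2$.
\end{lemma}

\begin{proof}
The glue code of the Niemeier lattice $L$ of type $D_4^6$ is the hexacode, of minimal weight $4$. It has words $c,c'$ such that $c$, $c'$ and $c+c'$ all have support $\{1,2,3,4\}$. Lift $c,c'$ to $x=(x_i)$ and $y=(y_i)$ in $L$ as follows.

For $i\le4$ take $x_i^2=y_i^2=1$ and $x_i\cdot y_i=-\frac12$. Up to triality these vectors are $(1,0,0,0)$ and $-\frac12(1,1,1,1)$. The roots having even product with both are orthogonal to both, and form a system $A_2^{(i)}$. For $i=5,6$ take $x_i=(1,-1,0,0)$ and $y_i=(0,1,-1,0)$. Then no root of that component has even product with both.

Fix roots $\alpha,\beta\in A_2^{(3)}$ with $\alpha\cdot\beta=1$. The first $D_4$, the system $A_2^{(2)}$ and $\alpha$ span a primitive sublattice of $L$. Its complement $W'$ has determinant $24$ and root system $A_1^3D_4^3$. Let
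\[W_1=\{w\in W' : w\cdot x\equiv w\cdot y\equiv0 \bmod 2\}.\]
Its determinant is $384$ and its root system is $A_2^{(4)}$.

The vectors $(x-x_1)/2$ and $(y-y_1)/2$ of $W_1^*$ have Gram matrix $\frac78A_2$. They generate a subgroup $(\Z/8)^2$ of $W_1^*/W_1$, which carries the $2$-part of the discriminant form of $A_2(8)$. The vector $\beta-\alpha/2$ is orthogonal to them, has order $2$ and square $3/2\equiv-1/2$. The $3$-part of the form is the negative of that of $A_2$, as it is for $A_2(8)$.
\end{proof}

\begin{lemma}\label{W2}
There is a pair $(T_2,W_2)$ such that $W_2$ has no roots, together with orthonormal vectors $e_1,\dots,e_4\in W_2^*$ such that:
\begin{enumerate}
\item $W_2^*\cap\bigoplus\Q e_j=\bigoplus\Z e_j$;
\item the classes of the $e_j$ correspond to the four classes $u/2\in T_2^*/T_2$, where $u$ runs over the roots of $T_1$.
\end{enumerate}
Every nontrivial sign change of the $e_j$ acts nontrivially on $W_2^*/W_2$.
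\end{lemma}

\begin{proof}
In the Niemeier lattice of type $E_6^4$, let $e_0,\dots,e_4$ be standard coordinates for a $D_5$ in the second component. Let $W'$ be the complement of the first component and of $2e_0$. It has determinant $12$ and root system $D_4E_6^2$.

Write $A_2=\Z[\omega]$ and $\theta=\sqrt{-3}$. The roots of $E_6\supset A_2^3$ are those of $A_2^3$ and the vectors $\pm\theta^{-1}(\omega^i,\omega^j,\omega^k)$. In the last two components take $x_3=(-1,1,1)$ and $x_4=(1,-1,2)$. Set
\[x=2e_1+2e_3+x_3+x_4,\qquad y=2e_2+2e_3+\omega x_3+\omega x_4,\]
and let $W_2\subset W'$ be the kernel of $\varphi(w)=(w\cdot x,w\cdot y)\bmod 4$.

The $\varphi(e_j)$, $1\le j\le4$, are the four $2$-torsion points of $(\Z/4)^2$, so $\varphi$ kills no root of $D_4$. It kills no root of either $A_2^3$. To kill one of the other roots, it would be necessary that $4$ divide $-\omega^i+\omega^j+\omega^k$ or $\omega^i-\omega^j+2\omega^k$. These numbers are nonzero modulo $\theta$ and have absolute value less than $4$. So $W_2$ has no roots.

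We have $x^2=y^2=26$ and $x\cdot y=-5$. Over $\Z_2$ this gives $W'=A_2\oplus K$ and $W_2=A_2(16)\oplus K$, where $K$ has the discriminant form of $\langle-4\rangle$. The $3$-part of the form is that of $A_2$, hence that of $A_2(16)$. This defines the pair.

The classes $u/2$ are the sums of $a/2$ and a $2$-torsion class of $A_2(16)$. All four occur, for $u=a,b_1,b_2,3a+w_1-w_2$. The vector $e_4$ represents the element of order $2$ in $K^*/K$, and the $e_j-e_4$ represent the $2$-torsion of $W'/W_2$. This proves (2).

The projection of $W'$ to $\bigoplus_{j\ge1}\Q e_j$ is $\bigoplus\Z e_j$. So is that of $W_2$, because $\varphi$ is onto already on the third component. This proves (1). For the last assertion, apply the sign change to $x/4$, to $y/4$, and to the projection of a root of the second component outside $D_5$.
\end{proof}

\begin{lemma}\label{action}
For $m=1,2$ the action of $\Gamma$ on $T_m$ extends to $\Lambda$, fixing $U$, so that each $s_u$ acts as the product of the reflections in $m$ orthogonal roots. Up to sign, these are the only roots orthogonal both to $\Lambda^\Gamma$ and to some period in $\D$. Moreover $W_1^\Gamma=W_1$ and $\rk W_2^\Gamma=13$.
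\end{lemma}

\begin{proof}
For $m=1$ extend by the identity. For $m=2$ use the roots $u/2\pm e_j$, with $j$ given by Lemma \ref{W2}(2). The product of their reflections acts as $s_u$ on $T_2$ and changes the sign of $e_j$. By the last assertion of that lemma, the group generated by these products maps isomorphically to $\Gamma$.

A root orthogonal to $\Lambda^\Gamma$ and to a period has the form $t+v$, with $v\in\bigoplus\Z e_j$ and with $t\in T_2^*$ zero or of negative square. Neither $T_2$ nor $W_2$ has roots. Hence $v=\pm e_j$, and $2t\in T_2$ has square $-4$.
\end{proof}

\begin{thm}\label{examples}
There are rigid Calabi-Yau threefolds $X_1,X_2$ with flat elliptic fibrations over Hirzebruch surfaces such that:
\begin{enumerate}
\item $X_1$ has Mordell-Weil rank $15$ and $h^{1,1}=20$;
\item $X_2$ has Mordell-Weil rank $13$ and $h^{1,1}=16$, and only finitely many of its fibers are reducible.
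\end{enumerate}
\end{thm}

\begin{proof}
Let $f\in U$ be primitive and isotropic. Consider the roots of $\Lambda$ orthogonal to some period in $\D$. Their projections to $(\Lambda^\Gamma)^*$ have square at least $-2$. The nonzero projections therefore define a locally finite set of walls in the positive cone of $\Lambda^\Gamma$, and the walls not passing through $f$ avoid a horoball at $f$. Choose $\eta\in\Lambda^\Gamma$ in that horoball and on no wall.

By the Torelli theorem and surjectivity of the period map, every point of $\D$ gives a marked K3 surface on which $\eta$ is nef, and then $f$ is nef too. By Lemma \ref{action}, $\eta$ is ample except at the points $u$, where it contracts $m$ disjoint $(-2)$-curves. Away from these points the marked surfaces form a family on which $\Gamma$ acts freely. It descends to $\P^1$ minus eight points.

Near $u$, the period $z$ of each contracted curve is a coordinate on $\D$, and $z^2$ is a coordinate on $\P^1$. The deformation space of the nodal surface is the quotient of that of its resolution by the $m$ reflections, and each node is smoothed with parameter $z^2$ \cite{BW}. So we can fill in eight fibers with $m$ nodes each, and obtain a smooth compact threefold $X_m\to\P^1$.

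The Hodge metric is continuous at the nodal fibers, and its curvature is the hyperbolic area form divided by $2\pi$. By Lemma \ref{curve} the Hodge bundle is $\co(2)$. Hence $K_{X_m}$ is trivial and $h^1(\co)=h^2(\co)=0$. By the Leray sequence $b_2=\rk\Lambda^\Gamma+1$, and each class in $\Lambda^\Gamma$ comes from a line bundle. Since $\eta$ is relatively ample, $X_m$ is projective. Its Euler number is $48-8m$, so $h^{2,1}=0$.

On every fiber $f$ defines an elliptic pencil without base points. This gives an equidimensional, hence flat, morphism to a $\P^1$-bundle over $\P^1$. A class in $U$ of degree one on $f$ gives a rational section. The very general K3 fiber has Picard lattice $U\oplus W_m(-1)$, so its Mordell-Weil group is $W_m$ modulo its roots. The sections of $X_m$ are the $\Gamma$-invariant ones. Their rank is $17-2$ for $m=1$ and $13$ for $m=2$.

For $m=2$ the very general K3 fiber contains no reducible elliptic fiber, and each K3 fiber contains only finitely many. This proves the last claim.
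\end{proof}

\section{Weierstrass models over $\P^2$}\label{secP}

\begin{thm}\label{plane}
A Weierstrass model over $\P^2$ as in Theorem \ref{model} has Mordell-Weil rank at most $16$.
\end{thm}

\subsection{The extension defined by the sections}

Let $\Delta=\bigcup\Delta_i$ be the reduced discriminant, and let $\V=R^1\pi_*\C$ on $B^\circ=\P^2\setminus\Delta$. The invariants of a meridian of $\Delta_i$ have codimension $c_i=1$ in $\V$ for multiplicative reduction, and $c_i=2$ for additive reduction. Thus
\[D:=\sum c_i\deg\Delta_i\le36 .\]
Since $\V$ is semisimple, nontrivial and of trivial determinant, it has no invariants.

Let $\IC$ be the intersection complex of $\V$, starting in degree $0$. The group $M=IH^1(\P^2,\V)$ consists of the classes in $H^1(B^\circ,\V)$ which vanish on all meridians. Put $n=\dim M+2$. For a general line $\ell$, with $j:\ell\cap B^\circ\to\ell$, the Lefschetz theorem embeds $M$ in $H^1(\ell,j_*\V)$. This space has dimension $D-4$, so $n<D$.

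Every rational section is regular over $B^\circ$ and has a class in $H^1(B^\circ,\V)$. On a very general line these classes lie in $H^1(\ell,j_*\V)$, and independent sections have independent classes \cite{CZ}. So the Mordell-Weil rank is at most $n-2$. Let
\[0\to\V\to\E\to M\otimes\C_{B^\circ}\to0\]
be the tautological extension. It has rank $n$, and the invariants of a meridian of $\Delta_i$ still have codimension $c_i$.

Consider the lines through a general point. A line $\ell$ in this pencil which is not transverse to $\Delta$ fails to be so at exactly one point $p$. Either $p$ is a simple tangency, or $p$ is singular on $\Delta$ and $\ell$ is not in the tangent cone. Set $e_p=\sum c_i(\Delta_i\cdot\ell)_p$. On a nearby line, take the meridians of the points of $\Delta$ close to $p$, and let $n_p$ be the codimension of their common invariants in $\E$.

\subsection{Two inequalities}

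\begin{lemma}\label{lower}
$\sum_p(e_p-n_p)\ge 2D-2n$.
\end{lemma}

\begin{proof}
Let $h^0_p,h^1_p$ be the dimensions of the cohomology of the stalk $\IC_p$. For a small ball $N_p$ around $p$, the map $M\to H^1(N_p\setminus\Delta,\V)$ factors through this stalk. So the invariants of $\E$ on $N_p\setminus\Delta$ have codimension at most $2-h^0_p+h^1_p$. Therefore
\[m_p:=e_p-2+h^0_p-h^1_p\le e_p-n_p .\]
The Euler characteristic of $\IC$ is $4-D$ on a general line of the pencil, and $4-D+m_p$ on the line through $p$. Computing it on the blow-up of the base point gives
\[\dim IH^2(\P^2,\V)-2(n-2)+2=2(4-D)+\sum m_p .\]
It remains to show that $\dim IH^2\ge2$. Take a smooth projective model over $\P^2$ which is unchanged over $B^\circ$. By the decomposition theorem \cite{BBD}, its $H^3$ is the sum of $IH^2(\P^2,\V)$ and of classes which vanish over $B^\circ$. The latter lie in $H^{2,1}\oplus H^{1,2}$, which has codimension $2$.
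\end{proof}

\begin{lemma}\label{upper}
$D+\sum_p(e_p-n_p)\le D^2/n$.
\end{lemma}

\begin{proof}
If $\V$ is reducible, it is the sum of two complex conjugate local systems, and so is $\E$. Passing to one summand halves $c_i,D,n,e_p$ and $n_p$. We may thus assume that $\V$ is irreducible, of rank $1$ or $2$.

\emph{The surface.} Blow up the base point of the pencil. Make a base change $C\to\P^1$, of degree $\nu$, which splits $\Delta$ into sections $\sigma_i$. We index the $c_i$ by these sections, so that $\sum c_i=D$. Each $\sigma_i$ is numerically the pullback of a line, so $\sigma_i\cdot\sigma_j=\nu$ for all $i,j$.

Blow up points lying on at least two sections until the strict transforms $\tilde\sigma_i$ are disjoint. Each center $q$ is a smooth point of its fiber. Let $I_q$ be the set of sections through $q$, let $e_q=\sum_{I_q}c_i$, and let $G_q$ be the total transform of the exceptional curve. The $\tilde\sigma_i$ and the modified fibers form a simple normal crossing divisor.

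\emph{The filtrations.} Near $\tilde\sigma_i$ let $K_i\subset\E$ be the invariants of the meridian. Near $q$ let $K_q\subset\E$ be the common invariants of the meridians of the sections in $I_q$, taken in a small disc in a nearby fiber. This is a local subsystem, of codimension $n_q$ with $1\le n_q\le e_q$. We have $K_q\subset K_i$ for $i\in I_q$. We also have $K_q\subset K_{q'}$ if $q\le q'$, meaning that $q'$ is equal or infinitely near to $q$.

Along $\tilde\sigma_i$, give a vector weight $0$ if it lies in $K_i$ and weight $1$ otherwise. Along the exceptional curve of $q'$, give $v$ the weight $\sum e_q/n_q$, summed over the $q\le q'$ with $v\notin K_q$. Use weight $0$ on the remaining components.

We have $G_q\cdot G_{q'}=-\delta_{qq'}$, while $\tilde\sigma_i\cdot G_q$ is $1$ for $i\in I_q$ and $0$ otherwise. At each crossing all the subspaces involved are nested. The formulas of Theorem \ref{BG} give
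\begin{gather*}
c_1(\E)=-\sum c_i\tilde\sigma_i-\sum e_qG_q,\qquad c_1(\E)^2=\nu D^2,\\
2\,\mathrm{ch}_2(\E)=\Big(\nu D-\sum e_q\Big)+2\sum\frac{e_q^2}{n_q}-\sum\frac{e_q^2}{n_q}
=\nu D+\sum\frac{e_q}{n_q}(e_q-n_q).
\end{gather*}

\emph{Stability.} On a general fiber $F$ the system $\V$ is irreducible, and no nonzero class of $M$ vanishes. So every nonzero subsystem $\E'\subset\E$ contains $\V$, and $c_1(\E')\cdot F=-D$. If $\E'$ is proper, then $-D/\rk\E'<-D/n$. Only finitely many classes $c_1(\E')$ occur. Hence $\E$ is stable for an ample class close to $F$, and Theorem \ref{BG} yields
\[\nu D+\sum_q\frac{e_q}{n_q}(e_q-n_q)\le\frac{\nu D^2}{n}.\]

All the terms of the sum are nonnegative. Take a point of $C$ over the line through $p$, with ramification index $\epsilon$. If $p$ is singular, the sections through $p$ agree to order at least $\epsilon$. This gives $\epsilon$ centers with $(e_q,n_q)=(e_p,n_p)$. If $p$ is a tangency there are $\epsilon/2$ such centers, and $e_p=2n_p$ because the two meridians coincide. In both cases the contribution is at least $\epsilon(e_p-n_p)$. For each $p$ the indices $\epsilon$ add up to $\nu$.
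\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
The two lemmas give $n(3D-2n)\le D^2$, that is, $(D-n)(D-2n)\ge0$. Since $n<D$, we get $n\le D/2\le18$.
\end{proof}

\section{Weierstrass models over Hirzebruch surfaces, the bound}\label{secF}

\begin{thm}\label{ruled}
A Weierstrass model over a Hirzebruch surface as in Theorem \ref{model} has Mordell-Weil rank at most $16$.
\end{thm}

\begin{proof}
The ruling gives a family of elliptic K3 surfaces $S_s$ over an open subset of $\P^1$. Suppose that there are $17$ independent sections. They stay independent on the very general $S_s$. Let $W(-1)\subset H^2(S_s,\Z)$ be the primitive sublattice rationally spanned by their images under the Shioda map. It is orthogonal to the zero section and to all fiber components, so it has no roots.

The fiber and the zero section span a copy of $U$. Let $T$ be the complement of $U\oplus W(-1)$. Then $(T,W)$ is a pair, and the periods lie in $\D$. The monodromy fixes $U\oplus W(-1)$, so it lies in $\Gamma_T$.

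Let $\Omega$ be the holomorphic $3$-form. For local coordinates $s$ on $\P^1$, the functions $H(s)=\int_{S_s}|\Omega/ds|^2$ define a singular metric on $\co(2)$. They are locally integrable, since $\int|\Omega|^2<\infty$. They are locally bounded away from $0$, as one sees by integrating near a point of the zero section, where the map to $\P^1$ is smooth and $\Omega\ne0$.

\emph{Nonconstant periods.} The curvature of the metric is the pullback of the hyperbolic area form, divided by $2\pi$. The function $-\log H$ is subharmonic and bounded above near the punctures, so it extends subharmonically across them. The pullback therefore has total area at most $4\pi$. The period map extends to a surjection from $\P^1$ onto the compactification of $\Gamma_T\backslash\D$. Hence this curve has genus $0$ and area at most $4\pi$. Propositions \ref{area} and \ref{det} now contradict each other, whether or not $T$ is primitive.

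\emph{Constant periods.} The monodromy preserves a positive plane, so it is finite. Near each puncture the period is $s^{-\beta}$ times a unit times a fixed vector, and $0\le\beta<1$ by the two properties of $H$. The metric is flat elsewhere, so $\sum\beta=2$. Some monodromy $\gamma$ thus rotates the positive plane nontrivially.

If $\gamma=-1$ on the negative line, then $(\gamma-1)T^*\subset T$ gives $d\le|\det(\gamma-1)|\le8$. Such a $T$ is primitive, contrary to Proposition \ref{det}(1). Otherwise the positive plane is rational and $\gamma$ is trivial on its complement in $\Lambda$. The same argument shows that the transcendental lattice of $S_s$ has rank $2$ and determinant at most $4$. On these two K3 surfaces every elliptic fibration has rank at most $1$ \cite{Ni}, again a contradiction.
\end{proof}

\begin{thm}\label{main}
Every elliptic Calabi-Yau threefold $X\to B$ has $\rk\MW(X/B)\le16$. The highest rank which occurs is $15$ or $16$.
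\end{thm}

\begin{proof}
The rank depends only on the generic fiber, so we may use Theorem \ref{model}. Over an Enriques surface the fibration becomes a product on the K3 cover, with the covering involution acting by $-1$ on the fiber. All sections are then $2$-torsion. The other cases are Theorems \ref{plane} and \ref{ruled}. Rank $15$ occurs by Theorem \ref{examples}.
\end{proof}

\appendix

\section{Review of background material}

\begin{thm}[{\cite{Gr,Na}; see also \cite[\S2]{GMPSW}}]\label{model}
An elliptic Calabi-Yau threefold is birational, as a fibration, to a Weierstrass model $y^2=x^3+fx+g$ which is minimal in codimension one, with $f\in H^0(-4K_B)$ and $g\in H^0(-6K_B)$. The base $B$ is a smooth rational or Enriques surface. After contracting $(-1)$-curves, a rational $B$ is $\P^2$ or a Hirzebruch surface.
\end{thm}

\begin{thm}[{\cite[\S1.1.2 and \S6]{Mo}}]\label{BG}
Let $Z=\bigcup Z_i$ be a simple normal crossing divisor on a smooth projective surface. Let $\E$ be a local system of rank $n$ on its complement, with an increasing real filtration by local subsystems near each $Z_i$. Let $A_i$ multiply each graded piece by its weight, and set
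\[c_1(\E)=-\sum_i\tr(A_i)Z_i,\qquad 2\,\mathrm{ch}_2(\E)=\sum_{i,j}\tr(A_iA_j)\,Z_i\cdot Z_j .\]
For $i\ne j$ the trace is taken at each crossing, in a common splitting of the two filtrations. Suppose that, for some ample class, every nonzero proper local subsystem with the induced filtrations has smaller slope than $\E$. Then $2\,\mathrm{ch}_2(\E)\le c_1(\E)^2/n$.
\end{thm}

\begin{thm}[{\cite{Ko}, \cite[Chapters 24, 26, 39]{Vo}}]\label{vol}
Let $O$ be an order of reduced discriminant $N=\prod N_p$ in an indefinite quaternion algebra over $\Q$. For $p\mid N$ let $\varepsilon_p=1,0,-1$ according as $O_p$ modulo its radical is $\F_p\times\F_p$, $\F_p$ or $\F_{p^2}$. Let $i_p=[\Z_p^\times:\operatorname{nrd}O_p^\times]$. The group $O^1$ of units of norm one has coarea
\[\frac\pi3\prod_{p\mid N}a_p,\qquad a_p=\frac{N_p(1-p^{-2})}{i_p(1-\varepsilon_p/p)} .\]
If $\varepsilon_p\ne0$ then $i_p=1$. If $N_p=p$, then $\varepsilon_p=1$ when the algebra splits at $p$ and $\varepsilon_p=-1$ otherwise.
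\end{thm}

We use discriminant forms as in \cite{Nk}, and the following facts from \cite{CS}.
\begin{itemize}
\item A Niemeier lattice with Coxeter number $h$ has $24h$ roots, and $\sum_\alpha(\alpha\cdot x)^2=2hx^2$.
\item The Weyl vector of an irreducible root system of rank $l$ and Coxeter number $h$ has square $lh(h+1)/12$. It is a shortest weight orthogonal to no root.
\item A lattice of minimum at least $4$ and rank $1,\dots,7$ has determinant at least $4$, $12$, $32$, $64$, $128$, $192$, $256$ respectively.
\end{itemize}

\section{Derivation of the area bound}

\begin{proposition}\label{area}
Let $T$ be even of signature $(2,1)$, and let $A$ be the area of $\Gamma_T\backslash\D$.
\begin{enumerate}
\item If $d=384$, then $A\ge4\pi$.
\item If $A\le4\pi$, then $d\le384$ and $125\nmid d$.
\item Suppose that $A\le4\pi$, that $\Gamma_T\backslash\D$ has genus $0$, and that $T$ is not primitive. Then $T$ is isotropic, and $d=54$ or $d\mid128$.
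\end{enumerate}
\end{proposition}

\begin{proof}
The even Clifford algebra $O$ of $(T,x^2/2)$ is a quaternion order with $N=d/2$. We compare $\Gamma_T$ with $O^1$ as in \cite[\S2]{MP}. Embed $T$ primitively in $\Lambda$, and extend $\gamma\in\Gamma_T$ by the identity on $T^\perp$. It is induced by a homogeneous element $g$ of the Clifford algebra of $T\otimes\Q$, unique up to a scalar. Every isometry of the unimodular lattice $\Lambda\otimes\Z_p$ is induced by a Clifford unit. So we can scale $g$ to be a unit in the Clifford algebra of $\Lambda$, and hence in that of $T$.

If $g$ is even, it lies in $O^1$ because $\gamma$ preserves $\D$. If a prime $p$ divides all $x^2/2$, odd elements are nilpotent modulo $p$, so $g$ is even. Thus
\begin{equation}\label{A}
A\ge\frac\pi6\prod a_p,\qquad\text{and}\qquad A\ge\frac\pi3\prod a_p\ \text{ if $T$ is not primitive}.
\end{equation}

Clearly $i_p\le2$ for odd $p$, and $i_2\le4$. We claim that $i_2\ge2$ implies $16\mid N$, and that $i_2=4$ implies $64\mid N$. In these cases $\varepsilon_2=0$, so all traces are even. The norm form of $O_2$ is then $t^2+\psi$, where $\psi$ has an integral $3\times3$ Gram matrix $G$. Its determinant is $N^2/16$ times the square of a unit.

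Let $i_2\ge2$. Then $\psi$ takes no value $\equiv3\bmod4$. Moreover $G$ has no unimodular binary summand, since otherwise the values of $t^2+\psi$ would generate $(\Z/8)^\times$. So either $G\equiv0\bmod2$, or $G=\langle c\rangle\oplus2G'$ with $c\equiv1\bmod4$ and $G'$ even. If $\det G'$ were odd it would be $\equiv3\bmod4$, and $\det G$ would not be a square. In both cases $8\mid\det G$, so $16\mid N$. If $i_2=4$, all values of $\psi$ are divisible by $8$. Then $G$ is four times an even matrix, so $128\mid\det G$ and $64\mid N$.

The claim gives the following lower bounds:
\[\begin{array}{c|cccccccc}
N_2&2&4&8&16&32&64&128&\ge256\\\hline
a_2\ge&1&2&4&6&12&12&24&48
\end{array}\]
For odd $p$ we have $a_p\ge p-1$ if $N_p=p$, and $a_p\ge N_p(1-p^{-2})/2$ otherwise. For $N=192$ the product is at least $24$, which proves (1).

If the product over odd $p$ is at most $1,2,6,12,24$, then the odd part of $N$ is at most $1,3,9,27,75$ respectively. So $\prod a_p\le24$ forces $N\le192$ and $125\nmid N$. This proves (2).

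In (3), $O=\Z+pO'$ for a prime $p$ and an order $O'$, so $p^3\mid N$. Such an order has no element of discriminant $-3$ or $-4$. Hence $\Gamma_T$ acts freely on $\D$. A quotient of genus $0$ must then have cusps, so $T$ is isotropic and the algebra is split. Now $a_l\ge4$ for every odd prime $l\mid N$, and $a_2\ge2$ if $N$ is even. By \eqref{A} the product is at most $12$. If $p$ is odd, this forces $N=27$. If $p=2$, it forces $N\mid64$.
\end{proof}

\section{Derivation of the determinant bound}

\begin{proposition}\label{det}
Let $(T,W)$ be a pair such that $W$ has no roots.
\begin{enumerate}
\item If $T$ is primitive and $125\nmid d$, then $d>384$.
\item If $T$ is isotropic, then $d\ne54$ and $d\nmid128$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (2)]
A maximal even overlattice of $T$ is $U\oplus\langle2k\rangle$ with $k$ squarefree. If $i$ is its index, then $d=2ki^2$. We must exclude $k=1$ with $i\le8$, and $k=2,3$ with $i\le4$.

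For $k=1,2,3$ the corresponding overlattice $W'$ of $W$ is the complement of $E_7$, $D_7$ or $E_6\oplus A_1$ in a Niemeier lattice. By Niemeier's list, $W'$ contains $A_8$ in the first case and $A_4$ in the others. So it contains $A_i$. Two of the $i+1$ partial sums of the simple roots of $A_i$ agree in $W'/W$. Their difference is a root of $W$.
\end{proof}

\begin{proof}[Proof of (1)]
Suppose that $d\le384$.

\emph{Step 1: a complement containing $A_4$.} By \cite[\S\S1.9--1.10]{Nk} there is a positive definite even lattice $T_0$ of rank $7$ which is isometric to $T(-1)\oplus U^2$ over every $\Z_p$. Since $T$ is primitive, $T_0\otimes\Z_p$ contains $U^2\oplus\langle2c\rangle$ for a unit $c$. We check that it contains $A_4$.

For $p\ne2,5$, a unimodular lattice of rank $5$ contains all those of rank $4$. For $p=2$ we have $A_4\simeq U\oplus A_2$ and $A_2\subset U\oplus\langle2c\rangle$. For $p=5$ we have $A_4\simeq A_3\oplus\langle20\rangle$. As $125\nmid d$, the complement of $A_3$ contains a unimodular ternary lattice, or a unimodular binary lattice scaled by $5$. Both represent $20$.

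Changing $T_0$ in its genus, we may thus assume that $A_4\subset T_0$ \cite[102:5]{OM}. Glue $T_0$ and $W$ to a Niemeier lattice $L$, of Coxeter number $h$.

If the roots of $T_0$ have rank at most $5$, let $R$ be the lattice they generate. Otherwise let $R$ be generated by all the roots in a six-dimensional space spanned by $A_4$ and two more roots of $T_0$. The possible $R$ are listed below. None has a proper even overlattice with the same roots, so $R$ is a primitive sublattice.

Let $P$ be the projection of $T_0$ away from $R$. It has rank $k=7-\rk R$ and determinant $d/\det R$. Let $\Phi$ be the set of roots of $L$ orthogonal to $R$. Since $W$ has no roots, each $\alpha\in\Phi$ projects to a nonzero vector $\alpha_P\in P^*$.

\emph{Step 2: the case $k=1$.} A generator of $P$ is at least as long as the Weyl vector of $\Phi$. Since $\rk\Phi\le18$, the Cauchy-Schwarz inequality gives
\[d\ge\det R\cdot|\Phi|(|\Phi|+18)/216 .\]
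Let $S$ be a component of $R$, with $|S|$ roots, and let $\mu_S$ be the minimum of $S^*$. The squares of the projections of the roots of $L$ to $S^*$ add up to $2h\rk S$. So at most $|S|+(2h\rk S-2|S|)/\mu_S$ roots are not orthogonal to $S$. Subtracting from $24h$, and using that $h$ is at least the Coxeter number of each $S$, we obtain:
\[\begin{array}{c|ccccccc}
R&A_4A_1^2&A_4A_2&A_5A_1&D_5A_1&A_6&D_6&E_6\\\hline
|\Phi|\ge&72&82&96&126&126&180&216\\
d\ge&600&569&608&672&588&660&702
\end{array}\]
This contradicts $d\le384$.

\emph{Step 3: a trace inequality for $k=2,3$.} Now $R$ is $A_4$, $A_4A_1$, $A_5$ or $D_5$. Lift a nonzero vector of $P$ to $T_0$ with the shortest possible component in $R^*$. The lift is not a root. So the minimum of $P$ is at least $\mu=2.8$, $2.3$, $2.5$, $2.75$ respectively. Also $\det P\le b:=384/\det R$.

For an irreducible subsystem $C\subset\Phi$, let $t(C)$ be the sum of the squared lengths of the projections to $P\otimes\R$ of an orthonormal basis of its span. For mutually orthogonal subsystems,
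\begin{equation}\label{trace}
\sum t(C)\le k .
\end{equation}
Let the map from the root lattice $C$ to $P^*$ have kernel $C_0$ and image $I$, of rank $j\ge1$. The inequality of arithmetic and geometric means gives
\[t(C)\ge j\,(\det I\cdot\det C_0/\det C)^{1/j}.\]
Here $\det I\ge\det(P\cap I^\perp)/b$, and the numerator is at least $1$, $\mu$, $3\mu^2/4$ for $k-j=0,1,2$.

Since $C_0$ has no roots, $\det C_0/\det C\ge\delta_j$, with $\delta_j$ as in the table below. For $j=1$ this is the bound by the Weyl vector. For $j=2,3$ it follows from the minimal determinants in Appendix A. The only exception is $\delta_2(A_4)$. There $\det C_0\ge15$, because no two vectors of square $4$ in $A_4$ have product $2$.
\[\begin{array}{c|ccccccccc}
C&A_4&D_4&A_5&A_6&D_5&A_7&A_8&D_6&E_6\\\hline
\delta_1&10&14&35/2&28&30&42&60&55&78\\
\delta_2&3&3&16/3&64/7&8&16&64/3&16&64/3\\
\delta_3&4/5&1&2&32/7&3&8&128/9&8&32/3\\\hline
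u/\rk&.163&.165&.176&.192&.203&.201&.213&.235&.258\\
w/\rk&.433&.433&.461&.503&.565&.571&.577&.666&.769
\end{array}\]
The last two rows define numbers $u(C)$ and $w(C)$. For $k=3$ we have $b=76.8$ and
\[t(C)\ge\min\big\{5.88\,\delta_1/b,\ 2(2.8\,\delta_2/b)^{1/2},\ 3(\delta_3/b)^{1/3}\big\}\ge u(C).\]
For $k=2$ we have
\[t(C)\ge\min\big\{\mu\delta_1/b,\ 2(\delta_2/b)^{1/2}\big\}\ge2w(C)/\sqrt b,\]
where for $C=A_4$ we assert and use this only when $R=A_4A_1$.

The ratio $t(C)/\rk C$ is half the mean of $\alpha_P^2$ over the roots of $C$. By averaging over the Weyl group, the last two rows for $A_8,D_6,E_6$ remain valid for the larger systems of type $A,D,E$ respectively. We extend $u$ and $w$ in this way, set them to $0$ on $A_1,A_2,A_3$, and add over components. Then \eqref{trace} says that every subsystem of $\Phi$ considered below satisfies
\begin{equation}\label{need}
\begin{aligned}
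u&\le3\ \text{ if }R=A_4,&\qquad w&<6.2\ \text{ if }R=A_4A_1,\\
w&\le8\ \text{ if }R=A_5,& w&<9.8\ \text{ if }R=D_5 .
\end{aligned}
\end{equation}

\emph{Step 4: Niemeier's list.} Let $S$ be the component of $R$ containing $A_4$. Suppose first that $S$ lies in a component of $L$ of type $A$, so that $S\ne D_5$. Then $S^\perp$ contains one of the systems
\[\begin{array}{c|ccccccc}
&A_4^5&A_5^3D_4&A_6^3&A_7D_5^2&A_8^2&A_9D_6&D_7E_6\\\hline
u\ge&3.26&3.30&3.45&3.43&3.40&3.32&3.19\\
w\ge&8.66&8.64&9.05&9.64&9.23&9.18&9.27
\end{array}\]
or one of $A_{12}A_6$, $A_9D_9$, $A_{11}E_7$, $A_{18}$, which have $u>3.7$ and $w>9.9$. The first column occurs only for $S=A_4$.

Suppose next that $S$ lies in a component of type $D$ or $E$. If $S=A_5\subset D_9$, then $S^\perp$ contains $A_{15}$, with $w>8.6$. In all other cases it contains one of
\begin{gather*}
A_7^2D_5,\ A_9^2,\ D_6^3,\ E_6^3,\ A_{11}E_6,\ A_{11}D_7,\ D_8^2,\ A_{15}D_4,\\
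A_{17},\ E_7^2,\ D_{10}E_7,\ D_{12}D_6,\ D_{10}E_8,\ D_{16},\ E_8^2,\ D_{18}.
\end{gather*}
These have $u>3.6$ and $w\ge w(A_{17})=9.809$. So \eqref{need} fails whenever $R=S$.

Finally let $R=A_4A_1$. Then $\Phi$ is the complement of one root in the root system of $A_4^\perp$, which has $w>8.6$. Taking this complement lowers $w$ by at most $2.31$, unless the root lies in a component $D_5$. In that case it lowers $w$ by less than $2.83$, and the lists show that $w>9.6$ initially. Hence $w(\Phi)>6.2$, and \eqref{need} fails again.
\end{proof}

\end{document}
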